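# A Negative Partition Theorem for Pairs of Ordinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pairs of $\omega_2$ can be split into two classes so that no set of order type $\omega_1^{\omega+2}+\omega_1$ is homogeneous. Hence the Baumgartner–Hajnal theorem has no analogue for $\omega_2$ in any model of ZFC. The same is true of every double successor cardinal.

## 1. Introduction

If the pairs of natural numbers are colored with two colors, Ramsey's theorem provides an infinite set all of whose pairs have one color. Such a set is called *homogeneous*. On a successor cardinal there need not be a homogeneous set of full size. It is therefore natural to measure homogeneous sets by their order type, and to ask how long they can be.

We write
$$\lambda\to(\alpha,\beta)^2$$
if for every $F:[\lambda]^2\to\{0,1\}$ there is a homogeneous set of type $\alpha$ in color 0 or one of type $\beta$ in color 1. When $\alpha=\beta$ we write $\lambda\to(\alpha)^2_2$. Sums, products and powers are ordinal operations, except that $2^\nu$ is the cardinal power.

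For $\omega_1$ the answer is the best possible: Baumgartner and Hajnal [1] proved that $\omega_1\to(\alpha)^2_2$ for every $\alpha<\omega_1$. The corresponding question for the next cardinal goes back to Erdős and Hajnal (see [5], and Problem 1170 in [3]):

*Is it consistent that $\omega_2\to(\alpha)^2_2$ for every $\alpha<\omega_2$?*

Under the continuum hypothesis the relation holds for $\alpha=\omega_1+1$ by the Erdős–Rado theorem [4], and for $\alpha=\omega_1+n$, $n<\omega$, by Baumgartner, Hajnal and Todorčević [2]. The case $\alpha=\omega_1+\omega$ fails in $L$, by work of Rebholz [10] that followed a forcing construction of Prikry [9].

Large cardinals have given results in the positive direction. Laver [7] proved it consistent that $\omega_2\to(\omega_1\cdot2+1,\alpha)^2$ for all $\alpha<\omega_2$. Foreman and Hajnal [5] improved $\omega_1\cdot 2+1$ to $\omega_1^2+1$, using the continuum hypothesis and an $\aleph_1$-dense ideal on $\omega_1$. They also proved $\kappa^+\to(\alpha)^2_2$ for measurable $\kappa$ and all $\alpha$ below a very large ordinal $\Omega(\kappa)<\kappa^+$.

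We show in ZFC that the answer to the question is no.

**Theorem 1.** $\omega_2\not\to(\omega_1^{\omega+2}+\omega_1)^2_2$.

The proof works at every double successor cardinal. For the rest of the paper, $\nu$ is an infinite cardinal and $\kappa=\nu^+$.

**Theorem 1′.** $\kappa^+\not\to(\kappa^{\omega+2}+\kappa)^2_2$.

When $2^\nu>\kappa$, this follows from a classical result (Sierpiński [11] for $\nu=\omega$; see [4] for the general case):

**Theorem 2** (Sierpiński). $2^\nu\not\to(\nu^+)^2_2$.

The case that matters is thus $2^\nu=\kappa$, and there we prove more. For sets of ordinals, $A<Z$ means that every element of $A$ is less than every element of $Z$.

**Theorem 3.** *Assume $2^\nu=\kappa$. There is a coloring $F:[\kappa^+]^2\to\nu$ with the following property. If $A<Z$ are subsets of $\kappa^+$, $A$ has type $\kappa^{\omega+2}$ and $|Z|=\kappa$, then for some $x\in A$ the pairs $(x,z)$, $z\in Z$, take all $\nu$ colors.*

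A set of type $\kappa^{\omega+2}+\kappa$ is a union of two such sets $A<Z$. Merging all the nonzero colors therefore gives Theorem 1′ when $2^\nu=\kappa$.

If $A$ is somewhat longer, $Z$ can be smaller:

**Theorem 4.** *Assume $2^\nu=\kappa$. There is a coloring $F:[\kappa^+]^2\to\nu$ that takes all $\nu$ colors on $A\times Z$ whenever $A<Z$, $A$ has type $\kappa^{\omega+3}$ and $|Z|=\nu$.*

For $\nu=\omega$ the size of $Z$ in Theorem 4 is optimal. Indeed, let $[\omega_2]^2$ be colored with two colors, let $\alpha<\omega_2$ be a power of $\omega$, and take $2n$ ordinals above $\alpha$. Their colors divide $\alpha$ into finitely many pieces. One piece has type $\alpha$, and $n$ of the ordinals are joined to all of it in the same color.

Our method resembles one in the paper of Jech and Shelah [6] on partitions of pairs of finite sets. In the example of Laver presented there, the relevant countable sets are listed in advance. Each object determines a finite decreasing sequence of ordinals, and these ordinals take turns coloring a private part of a listed set in both colors. We do the same along the walks of Todorčević [12].

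The difficulty is that earlier ordinals in the sequence may already have colored everything that a later one needs. As with the good pairs of [6], we arrange that finitely many earlier decisions always leave a large reserve undecided. To this end, a step of a walk may act only if the whole walk has a length specified by that step. By the Milner–Rado paradox [8], a long set contains endpoints of walks of arbitrarily large length, and so any finitely many steps can be kept out of the way.

The walks, the Milner–Rado paradox, and the use of eventually different functions and of disjoint refinements are all standard. We prove the facts about them that we need.

## 2. Proof of Theorem 3

In this section and the next we assume $2^\nu=\kappa$.

For each limit ordinal $\beta<\kappa^+$ fix a closed unbounded set $C_\beta\subseteq\beta$ of type $\operatorname{cf}\beta$, and let $C_{\beta+1}=\{\beta\}$. For $x<z<\kappa^+$, the *walk* from $z$ to $x$ is the sequence
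$$z=z_0>z_1>\dots>z_n=x,$$
where $z_{j+1}$ is the least element of $C_{z_j}$ that is $\ge x$. Its *length* is $\ell(x,z)=n$, and its *code* is
$$\rho(x,z)=\langle\xi_0,\dots,\xi_{n-1}\rangle,\qquad \xi_j=\operatorname{tp}(C_{z_j}\cap x).$$
The set $C_{z_j}\cap x$ is a proper initial segment of $C_{z_j}$, so $\xi_j<\kappa$. Since $z_{j+1}$ is the $\xi_j$-th element of $C_{z_j}$, the walk is determined by $z$ and the code.

**Lemma 2.1.** *If $\delta<z<\kappa^+$ and $\operatorname{cf}\delta=\kappa$, then for all sufficiently large $x<\delta$,*
$$\rho(x,z)=\rho(\delta,z)^\frown\rho(x,\delta).$$

*Proof.* Let $z_0>\dots>z_n=\delta$ be the walk from $z$ to $\delta$. For $j<n$ the set $C_{z_j}\cap\delta$ has type less than $\kappa$, and so is bounded in $\delta$. If $x<\delta$ lies above these finitely many sets, then $C_{z_j}\cap x=C_{z_j}\cap\delta$ for all $j<n$. Hence the walk from $z$ to $x$ begins with $z_0,\dots,z_n$ and has the same first $n$ code entries. It then continues as the walk from $\delta$ to $x$. ∎

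**Lemma 2.2.** *If $B\subseteq\beta<\kappa^+$ and $B$ has type at least $\kappa^\omega$, then the numbers $\ell(x,\beta)$, $x\in B$, are unbounded.*

*Proof.* Let $x<x'<\beta$ with $\ell(x,\beta)=\ell(x',\beta)=n$. The two codes are different. At the first place $j$ where they differ, both walks are at the same ordinal, so $\xi_j<\xi'_j$. Thus $\{x<\beta:\ell(x,\beta)=n\}$ embeds into the lexicographic order on $n$-tuples from $\kappa$, and has type at most $\kappa^n$. As $\kappa^\omega$ is a power of $\omega$, a union of finitely many such sets has type less than $\kappa^\omega$. ∎

Next we define functions $f_z:\kappa\to\kappa$, $z<\kappa^+$, by recursion. Let $f_0$ be arbitrary. For $z>0$ choose a map $\pi$ from $\kappa$ onto $z$, and let
$$f_z(\xi)=\sup\{f_{\pi(i)}(\xi)+1:i\le\xi\}.$$
Any two of these functions agree only on a bounded set. Since $\kappa$ is regular, we get:

$(*)$ If $Z\subseteq\kappa^+$ has size $\nu$, then for all sufficiently large $\xi<\kappa$ the map $z\mapsto f_z(\xi)$ is one-to-one on $Z$.

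We shall often use the following facts. The ordinal $\kappa^{\tau+1}$ has cofinality $\kappa$, and each of its nonempty final segments has type $\kappa^{\tau+1}$.

**Lemma 2.3.** *Let $A\subseteq\kappa^+$ have type $\kappa^{\tau+2}$, let $\delta=\sup A$, and let $Z\subseteq\kappa^+$ be a set of $\nu$ ordinals greater than $\delta$. Then there are a set $B\subseteq A$ of type $\kappa^{\tau+1}$, with supremum $\beta<\delta$, and an ordinal $m<\kappa$ such that:*

1. *$\rho(\beta,z)=\rho(\delta,z)^\frown\rho(\beta,\delta)$ for all $z\in Z$;*
2. *$m$ is the largest entry of $\rho(\beta,z)$, for all $z\in Z$;*
3. *the map $z\mapsto f_z(m)$ is one-to-one on $Z$;*
4. *$\rho(x,z)=\rho(\beta,z)^\frown\rho(x,\beta)$ for all $x\in B$ and $z\in Z$.*

*Proof.* Choose $\mu<\kappa$ greater than all entries of all the codes $\rho(\delta,z)$, $z\in Z$, and so large that the conclusion of $(*)$ holds for every $\xi\ge\mu$. Since $\operatorname{cf}\delta=\kappa>|Z|$, there is an $\varepsilon<\delta$ such that the equation of Lemma 2.1 holds whenever $z\in Z$ and $\varepsilon<x<\delta$. We may assume that $\operatorname{tp}(C_\delta\cap\varepsilon)\ge\mu$.

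Let $B_0$ consist of the first $\kappa^{\tau+1}$ elements of $A$ above $\varepsilon$, and let $\beta=\sup B_0$. Then $\varepsilon<\beta<\delta$, which gives (1). Let $m$ be the largest entry of $\rho(\beta,\delta)$. The first entry of this code is $\operatorname{tp}(C_\delta\cap\beta)\ge\mu$. Hence $m\ge\mu$, and (2) and (3) follow.

Finally, $\operatorname{cf}\beta=\kappa$. By Lemma 2.1 applied to $\beta$ and each $z\in Z$, some nonempty final segment $B$ of $B_0$ satisfies (4). ∎

**Lemma 2.4.** *If $\eta<\kappa$ and $s_\gamma$, $\gamma<\eta$, are sets of size $\nu$, then there are pairwise disjoint sets $t_\gamma\subseteq s_\gamma$ of size $\nu$.*

*Proof.* We may assume $\eta>0$. As $|\eta|\le\nu$, we can list the indices $\gamma<\eta$ in a sequence of type $\nu$ in which each appears $\nu$ times. At each term $\gamma$, put into $t_\gamma$ an element of $s_\gamma$ not chosen before. This is possible because fewer than $\nu$ elements have been chosen. ∎

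We now construct the coloring. Because $2^\nu=\kappa$, the subsets of $\kappa$ of size $\nu$ can be enumerated as $s_\gamma$, $\gamma<\kappa$. By Lemma 2.4, for each $\eta<\kappa$ there is a function
$$d_\eta:\kappa\to\omega\times\nu$$
with the following property:

$(**)$ For every $\gamma<\eta$, the function $d_\eta$ takes each value in $\omega\times\nu$ at $\nu$ points of $s_\gamma$.

**Definition 2.5.** Let $x<z<\kappa^+$ and $\rho(x,z)=\langle\xi_0,\dots,\xi_{n-1}\rangle$. For $j<n$ let
$$m_j=\max\{0,\xi_0,\dots,\xi_{j-1}\},\qquad (p_j,q_j)=d_{\xi_j}\bigl(f_z(m_j)\bigr).$$
We say that step $j$ *claims $z$ for the length $p_j$*. Let $F(x,z)=q_j$, where $j$ is the first step that claims $z$ for the actual length $n$. If there is no such step, let $F(x,z)=0$.

**Remark.** The pair $(p_j,q_j)$ depends only on $z$ and $\xi_0,\dots,\xi_j$. So if $\rho(x,z)$ extends $\rho(\beta,z)$, then the first $\ell(\beta,z)$ steps of the two walks make the same claims.

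**Definition 2.6.** Let $Z$ be a set of $\nu$ ordinals between $\beta$ and $\kappa^+$. The pair $(\beta,Z)$ is *good for $n$* if there are fewer than $\nu$ elements $z\in Z$ such that some step of the walk from $z$ to $\beta$ claims $z$ for the length $n$.

**Lemma 2.7.** *Let $Z$ be as in Definition 2.6, and suppose that $\ell(\beta,z)=k$ for all $z\in Z$. Then there is a set $Y\subseteq Z$ of size $\nu$ such that $(\beta,Y)$ is good for all but finitely many $n$.*

*Proof.* For $j<k$, let $p_j(z)$ be the length for which step $j$ of the walk from $z$ to $\beta$ claims $z$. We shrink $Z$ in $k$ stages. At stage $j$, if $p_j$ is constant on some subset of the current set of size $\nu$, we pass to such a subset. Otherwise we leave the current set unchanged.

Let $Y$ be the final set. Each $p_j$ is either constant on $Y$, or takes every value at fewer than $\nu$ points of $Y$. Suppose that $n$ is not one of the at most $k$ constant values. Then $\{z\in Y:p_j(z)=n\text{ for some }j<k\}$ is a finite union of sets of size less than $\nu$. Hence $(\beta,Y)$ is good for $n$. ∎

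*Proof of Theorem 3.* Let $A<Z$, where $A$ has type $\kappa^{\omega+2}$ and $|Z|=\kappa$, and let $\delta=\sup A$. Since $\kappa$ is regular and uncountable, there is a set $Z_0\subseteq Z\setminus\{\delta\}$ of size $\nu$ on which $\ell(\delta,z)$ is constant.

Apply Lemma 2.3 to $A$ and $Z_0$, with $\tau=\omega$, to obtain $B$, $\beta$ and $m$. By (1), $\ell(\beta,z)$ has a constant value $k$ on $Z_0$. Let $Y\subseteq Z_0$ be given by Lemma 2.7. By (3), the set $\{f_z(m):z\in Y\}$ has size $\nu$, and so it is $s_\gamma$ for some $\gamma<\kappa$.

The elements $x\in B$ with $\operatorname{tp}(C_\beta\cap x)>\gamma$ form a nonempty final segment of $B$, which has type $\kappa^{\omega+1}$. By Lemma 2.2, we can choose $x$ in this segment so that $(\beta,Y)$ is good for
$$n=k+\ell(x,\beta).$$
Let $\eta=\operatorname{tp}(C_\beta\cap x)$; then $\eta>\gamma$. We show that the pairs $(x,z)$, $z\in Y$, take all colors.

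Let $z\in Y$. By (4), the walk from $z$ to $x$ has length $n$, its code extends $\rho(\beta,z)$, and $\xi_k=\eta$. By (2), $m_k=m$. Therefore
$$(p_k,q_k)=d_\eta(f_z(m)).$$

Now fix a color $q<\nu$. By $(**)$, there are $\nu$ elements $z\in Y$ with $d_\eta(f_z(m))=(n,q)$. Since $(\beta,Y)$ is good for $n$, one of these elements $z$ is not claimed for the length $n$ by any step $j<k$. For this $z$, the first step that claims it for the length $n$ is step $k$. Hence $F(x,z)=q$. ∎

This also completes the proof of Theorems 1 and 1′.

## 3. Proof of Theorem 4

When $Z$ has only $\nu$ elements, we may be unable to make the walks from $Z$ equally long, and then Lemma 2.7 does not apply. We change the rule for claims, and we list the sets together with more information.

A *task* is a triple $(s,N,q)$, where $s\subseteq\kappa$ has size $\nu$, $N:s\to\omega$, and $q<\nu$. Because $2^\nu=\kappa$, there are $\kappa$ tasks. Enumerate them as $(s_\gamma,N_\gamma,q^\gamma)$, $\gamma<\kappa$.

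**Lemma 3.1.** *For each $\eta<\kappa$ there is a function $d_\eta:\kappa\to\omega\times\nu$ with the following property. For every $\gamma<\eta$ and all sufficiently large $r<\omega$, there are $v\in s_\gamma$ and $p<\omega$ such that*
$$d_\eta(v)=(p,q^\gamma)\qquad\text{and}\qquad N_\gamma(v)\le r<p.$$

*Proof.* By Lemma 2.4, we can choose elements $v_{\gamma,i}\in s_\gamma$, for $\gamma<\eta$ and $i<\omega$, that are all distinct. Let
$$p_{\gamma,i}=i+N_\gamma(v_{\gamma,i+1}),\qquad d_\eta(v_{\gamma,i})=(p_{\gamma,i},q^\gamma),$$
and let $d_\eta$ have the value $(0,0)$ elsewhere.

Suppose that $r\ge N_\gamma(v_{\gamma,0})$, and let $i$ be least such that $r<p_{\gamma,i}$. If $i>0$, then $N_\gamma(v_{\gamma,i})\le p_{\gamma,i-1}\le r$. If $i=0$, then $N_\gamma(v_{\gamma,i})\le r$ by assumption. So $v=v_{\gamma,i}$ and $p=p_{\gamma,i}$ are as required. ∎

For $x<z$ with $\ell(x,z)=n$, define the pairs $(p_j,q_j)$ as in Definition 2.5, but using these new functions $d_\eta$. Let $F(x,z)=q_j$ for the least $j<n$ such that
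$$n-j<p_j,$$
and let $F(x,z)=0$ if there is no such $j$. Thus a step acts only when the remainder of the walk is short enough.

*Proof of Theorem 4.* Let $A<Z$, where $A$ has type $\kappa^{\omega+3}$ and $|Z|=\nu$, and let $q<\nu$. We may assume that $\sup A\notin Z$. Apply Lemma 2.3 with $\tau=\omega+1$, to obtain $B$ of type $\kappa^{\omega+2}$, $\beta$ and $m$.

For $z\in Z$, let $k(z)=\ell(\beta,z)$, and let $N(z)$ be the largest of the numbers $p_j$, $j<k(z)$, along the walk from $z$ to $\beta$. By (3), there is a $\gamma<\kappa$ such that
$$s_\gamma=\{f_z(m):z\in Z\},\qquad N_\gamma(f_z(m))=N(z)\ \text{ for all }z\in Z,\qquad q^\gamma=q.$$

For $\eta<\kappa$ let $B_\eta=\{x\in B:\operatorname{tp}(C_\beta\cap x)=\eta\}$. The sets $B_\eta$ with $\eta>\gamma$ are consecutive intervals of $B$, and their union is a nonempty final segment of $B$. If each of them had type less than $\kappa^\omega$, this segment would have type at most $\kappa^\omega\cdot\kappa=\kappa^{\omega+1}$, which is false. So we can fix $\eta>\gamma$ such that $B_\eta$ has type at least $\kappa^\omega$.

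By Lemma 2.2, there is an $x\in B_\eta$ for which $r=\ell(x,\beta)$ is large enough for Lemma 3.1 to apply to $\gamma$ and $\eta$. Hence there are $z\in Z$ and $p<\omega$ with
$$d_\eta(f_z(m))=(p,q)\qquad\text{and}\qquad N(z)\le r<p.$$

By (4), the walk from $z$ to $x$ has length $n=k(z)+r$, and its code extends $\rho(\beta,z)$. For $j<k(z)$ we have
$$n-j>r\ge N(z)\ge p_j,$$
so none of these steps acts. For $j=k(z)$ we have $\xi_j=\eta$ and, by (2), $m_j=m$. Thus $(p_j,q_j)=(p,q)$ and $n-j=r<p_j$. Therefore $F(x,z)=q$. ∎

## 4. Open problems

Theorem 1′ settles the question for the successor of every successor cardinal. It does not identify the least ordinal at which the relation provably fails, and it says nothing about successors of limit cardinals.

1. Is it consistent that $\omega_2\to(\alpha)^2_2$ for every $\alpha<\omega_1^{\omega+2}$?
2. Is it consistent that $\omega_2\to(\omega_1^\omega,\alpha)^2$ for every $\alpha<\omega_2$?
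3. Can there be an uncountable limit cardinal $\lambda$ such that $\lambda^+\to(\alpha)^2_2$ for every $\alpha<\lambda^+$? In particular, can the bound $\Omega(\lambda)$ of [5] be removed when $\lambda$ is measurable?

## References

[1] J. Baumgartner and A. Hajnal, *A proof (involving Martin's axiom) of a partition relation*, Fund. Math. 78 (1973), 193–203.

[2] J. Baumgartner, A. Hajnal and S. Todorčević, *Extensions of the Erdős–Rado theorem*, in: Finite and Infinite Combinatorics in Sets and Logic, Kluwer, 1993, 1–17.

[3] T. F. Bloom, *Erdős Problems*, www.erdosproblems.com.

[4] P. Erdős and R. Rado, *A partition calculus in set theory*, Bull. Amer. Math. Soc. 62 (1956), 427–489.

[5] M. Foreman and A. Hajnal, *A partition relation for successors of large cardinals*, Math. Ann. 325 (2003), 583–623.

[6] T. Jech and S. Shelah, *A partition theorem for pairs of finite sets*, J. Amer. Math. Soc. 4 (1991), 647–656.

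[7] R. Laver, *An $(\aleph_2,\aleph_2,\aleph_0)$-saturated ideal on $\omega_1$*, in: Logic Colloquium '80, North-Holland, 1982, 173–180.

[8] E. C. Milner and R. Rado, *The pigeon-hole principle for ordinal numbers*, Proc. London Math. Soc. (3) 15 (1965), 750–768.

[9] K. Prikry, *On a problem of Erdős, Hajnal and Rado*, Discrete Math. 2 (1972), 51–59.

[10] J. Rebholz, *Some consequences of the morass and diamond*, Ann. Math. Logic 7 (1975), 361–385.

[11] W. Sierpiński, *Sur un problème de la théorie des relations*, Ann. Scuola Norm. Sup. Pisa (2) 2 (1933), 285–287.

[12] S. Todorčević, *Walks on Ordinals and Their Characteristics*, Birkhäuser, 2007.
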